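\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calC}{\mathcal C}
\newcommand{\calM}{\mathcal M}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Ranexp}{\RR_{\mathrm{an,exp}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\el}{EL}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Mod}{Mod}

\title[Extremal length and the Teichm\"uller metric are tame]{The extremal length systole and the Teichm\"uller metric are tame}
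\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every moduli space of Riemann surfaces of finite type, the extremal length systole and the Teichm\"uller distance are definable in the o-minimal structure $\Ranexp$. It follows that the systole has finitely many strict local maxima, perfect points and critical values, and that metric balls and cut loci in moduli space fall into finitely many homeomorphism types. The main step is to show that the flat and the algebraic descriptions of quadratic differentials give rise to the same definable sets, which also yields a Chow theorem in flat coordinates.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{extremal length systole} $\sys(X)$ of a Riemann surface $X$ is the least extremal length of an essential closed curve on $X$. Its value is known only for the simplest surfaces and for a few very symmetric ones, such as the Bolza surface \cite{FMV}. For the cube punctured at its vertices, Dobchies and Fortier Bourque \cite{DF} expressed it through the root of a transcendental equation between hyperelliptic integrals. They expect closed formulas to be uncommon, but note that on any given punctured sphere the calculation can be reduced to finitely many finite-dimensional problems.

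This raises the question of what kind of function $\sys$ is on the moduli space $\calM_{g,n}$ of surfaces of genus $g$ with $n$ labelled punctures. The same question applies to the Teichm\"uller distance, which is a supremum of logarithmic ratios of extremal lengths. For hyperbolic length, local finiteness properties come from real-analyticity. That argument is not available here, even on compact sets, because the defining equations degenerate whenever singularities of the extremal quadratic differential collide. Indeed, Rees showed that the Teichm\"uller distance is $C^2$ off the diagonal but in general not $C^{2+\eps}$ \cite{Ree02,Ree04}, so it is not even locally subanalytic.

In this paper, we show that both functions nevertheless admit a finite description on the whole of moduli space. Call a set \emph{definable} if it is definable in $\Ranexp$, the structure generated by polynomials, the real exponential function, and analytic functions restricted to compact boxes. We view $\calM_{g,n}$ as a quasi-projective variety, hence as a semialgebraic set, and we always assume that $3g-3+n\geq 1$.

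\begin{thm}\label{thm:main}
The extremal length systole $\sys:\calM_{g,n}\to\RR$ and the Teichm\"uller distance $d:\calM_{g,n}\times\calM_{g,n}\to\RR$ are definable.
\end{thm}

We also prove that extremal length is definable jointly in the surface and the measured foliation (Theorem~\ref{thm:EL}).

Among the consequences is an analogue of Voronoi's theorem that there are finitely many perfect lattices in each dimension. As in Bavard's theory of generalized systoles \cite{Bav}, consider the differentials at $X$ of the extremal length functions of the curves that realize $\sys(X)$. We say that $X$ is \emph{perfect} if they affinely span the cotangent space to Teichm\"uller space, and \emph{critical} if their convex hull contains $0$. Every local maximum is critical.

\begin{cor}\label{cor:systole}
The following hold for each $(g,n)$.
\begin{enumerate}
\item The space $\calM_{g,n}$ has a finite partition into connected real-analytic manifolds on each of which $\sys$ is analytic.
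\item There is a finite list of formulas, built from algebraic coordinates by arithmetic operations, $\exp$, $\log$ and restricted analytic functions, such that $\sys$ is given at every point by one of them.
\item There are finitely many perfect points and finitely many strict local maxima, and $\sys$ takes finitely many values at critical points.
\item After finitely many values are removed from $\RR$, the map $\sys$ is a trivial fibration over each remaining interval.
\end{enumerate}
\end{cor}

The second statement is an existence result, and we do not exhibit the formulas. The first two statements also hold for $d$, with the same proof. For the next corollary, the \emph{cut locus} of $X$ is the set of $Y$ such that no $Z\neq Y$ satisfies $d(X,Z)=d(X,Y)+d(Y,Z)$.

\begin{cor}\label{cor:metric}
Every closed ball and every sphere in $(\calM_{g,n},d)$ is homeomorphic to a finite simplicial complex. As the centers and radii vary, the balls, spheres and cut loci fall into finitely many homeomorphism types.
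\end{cor}

Behind Theorem~\ref{thm:main} is a comparison between two descriptions of quadratic differentials. The pairs $(X,q)$ with $X\in\calM_{g,n}$ and $q$ a non-zero integrable holomorphic quadratic differential form an algebraic variety $\calQ_{g,n}$. Each pair can also be glued from the Euclidean triangles of a Delaunay triangulation. There are finitely many combinatorial types $\tau$ of such triangulations, and for each type the possible side vectors form a semialgebraic set $\Delta_\tau$.

\begin{thm}\label{thm:gluing}
The gluing maps $\Delta_\tau\to\calQ_{g,n}$ are definable. Consequently, a closed complex-analytic subset of a stratum of $\calQ_{g,n}$ is algebraic if and only if its preimage in each $\Delta_\tau$ is definable.
\end{thm}

For instance, a closed analytic subset is algebraic as soon as its preimage in each $\Delta_\tau$ consists of finitely many connected components of sections by complex linear subspaces. Filip's algebraicity theorem for affine invariant manifolds \cite{Fil} needs no such finiteness hypothesis, but it concerns real linear equations and relies on dynamics.

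The models for these results come from Hodge theory. Peterzil and Starchenko proved definability for the uniformization of the moduli space of abelian varieties on a fundamental domain \cite{PS13}, and Bakker, Klingler and Tsimerman proved it for period maps \cite{BKT}. The closest earlier results are that periods of algebraic families are definable on simply connected definable sets \cite{BM} and that parametric integrals of semialgebraic functions are definable \cite{CLR,CM}. See \cite{KL} for the transcendence theory of periods on strata. What these results do not say is which periods are the sides of a triangulation, and this is needed to recover a foliation or an extremal length. As for the distance on moduli space, it was described up to an additive error by Farb and Masur \cite{FM2} (see also \cite{Leu}), who also classified the eventually minimizing rays \cite{FM1}.

\subsection*{The general strategy}

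The proof has three steps:
\begin{enumerate}
\item show that only finitely many isotopy classes of Delaunay triangulations occur over a semialgebraic cell of quadratic differentials;
\item read off the horizontal foliation and the area from the side vectors, which gives extremal length and hence the distance between marked surfaces;
\item show that only finitely many changes of marking are needed to compute distances in moduli space.
\end{enumerate}

The first and last steps are not formal, because some basic objects of Teichm\"uller geometry are not definable. For example, a geodesic segment of length $1$ high in the cusp of $\calM_{1,1}$ can cross the real locus arbitrarily many times. The family of all unit geodesic segments is therefore not definable.

\subsection*{Outline of the proof}

In Section~\ref{sec:sparse}, we single out the flat geodesics that neither accumulate near a regular point nor wind many times around a long cylinder, and call them \emph{sparse}. The key estimate is that the argument of a meromorphic function of bounded degree has bounded variation along a sparse geodesic, however degenerate the surface is. Sparse geodesics thus cross some semialgebraic graph a bounded number of times, which gives step (1). Step (2) is carried out in Section~\ref{sec:EL}.

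Step (3) occupies Section~\ref{sec:minimizing}. We follow the Delaunay triangulation defined by squares along a Teichm\"uller geodesic. If it changes too often outside of long cylinders, then some combinatorial pattern repeats on a subsurface. The repetition produces a piecewise affine map that improves on the Teichm\"uller map there, so the geodesic does not minimize distance in moduli space. We collect the results in Section~\ref{sec:last}.

\section{Background}\label{sec:background}

This section fixes notation and states the known results that we use. Constants implied by $O(\cdot)$ and $\asymp$ depend only on $(g,n)$ unless we say otherwise.

\subsection*{Definable sets}

The structure $\Ranexp$ is o-minimal \cite{DM,DMM}. Its definable sets include the semialgebraic ones and are closed under Boolean operations, products and projections, hence under all first-order constructions such as suprema and derivatives. A map is definable if its graph is. We need the following facts.
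\begin{enumerate}[(D1)]
\item A definable set has a finite partition into definable \emph{cells}, which are analytic manifolds homeomorphic to Euclidean spaces, on each of which a given definable function is analytic \cite{DM}. In particular, it has finitely many connected components, and they are definable. It is also definably homeomorphic to a union of open simplices of a finite simplicial complex \cite[Chapter 8]{vdD}.
\item For a continuous definable map $A\to A'$ and finitely many definable subsets of $A$, there is a finite definable partition of $A'$ over each piece of which the map is definably a product, compatibly with the subsets \cite{Har}, \cite[Chapter 9]{vdD}.
\item Every definable function is given piecewise by finitely many formulas as in Corollary~\ref{cor:systole}(2) \cite[Corollary 4.7]{DMM}.
\item If $F(x,t)$ is semialgebraic and is integrable over $t\in[0,1]$ for each $x$, then $x\mapsto\int_0^1F(x,t)\,dt$ is definable \cite{CLR,CM}.
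\item A definable closed complex-analytic subset of a complex quasi-projective variety is algebraic \cite{PS09}.
\end{enumerate}
Facts (D1) and (D2) also hold with ``semialgebraic'' in place of ``definable''.

\subsection*{Moduli spaces}

Let $S$ be a closed oriented surface of genus $g$ with a set $P$ of $n$ labelled points. Let $\calT$ be its Teichm\"uller space, $d_\calT$ the Teichm\"uller distance, and $\Mod$ the mapping class group fixing $P$ pointwise. Then $\calM_{g,n}=\calT/\Mod$ and
\[
d(X,Y)=\min_{\phi\in\Mod}d_\calT(X,\phi Y).
\]
We write $\overline X$ for the surface $X$ with its punctures filled in.

The kernel of the action of $\Mod$ on $H_1(S,\ZZ/3\ZZ)$ acts freely on $\calT$. The quotient $\calM'$ is a smooth quasi-projective variety, finite over $\calM_{g,n}$, with a quasi-projective universal curve. Using the open stars of a semialgebraic triangulation, we cover $\calM'$ by finitely many contractible semialgebraic open sets and lift each of them to $\calT$. We call these lifts \emph{charts} and give them the semialgebraic structure of their images.

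Embed the universal curve in a projective space. On each fiber $\overline X$, let $f_X$ be the first ratio of homogeneous coordinates that defines a non-constant meromorphic function. These functions form a semialgebraic family and have bounded degree.

\subsection*{Quadratic differentials}

Our quadratic differentials $q$ are non-zero and holomorphic on $X$, with at most simple poles at the punctures. The set $\Sigma$ of \emph{singularities} of $q$ consists of its zeros and of all the punctures. It is non-empty and has $O(1)$ elements. The flat metric $|q|$ has cone angle $k\pi$ at a singularity, where $k\geq1$, and $k\geq3$ if the point is not a puncture. A \emph{saddle connection} is a geodesic segment between singularities whose interior avoids $\Sigma$. A homotopy class of arcs in $\overline X\setminus\Sigma$ contains at most one.

A \emph{cylinder} is a maximal open annulus in $\overline X\setminus\Sigma$ foliated by parallel closed geodesics. Each of its boundary circles contains a singularity. Its \emph{modulus} is its height divided by its circumference. If two distinct cylinders meet, then the closed geodesics through a common point cross the other cylinder, so the product of the two moduli is at most $1$. A family of disjoint cylinders has $O(1)$ members.

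The pairs $(X,q)$ with $X$ in a given chart form a semialgebraic set. By (D1) and (D2), we can partition it into finitely many semialgebraic cells $E$ over which the universal curve is semialgebraically trivial, compatibly with the singularities and their orders. We fix these cells and trivializations once and for all. Thus every $q\in E$ is a flat structure on $S$ with a fixed singular set $\Sigma_E\supseteq P$ and fixed cone angles. Since $E$ is connected, we may assume that this identification agrees with the marking.

\subsection*{Extremal length}

The extremal length $\el(\alpha,X)$ of a closed curve $\alpha$ is the supremum, over conformal metrics on $X$, of the squared infimal length of its homotopy class divided by the area. The systole is attained, and only by simple curves \cite[Section 3]{FMV}. It is bounded above on $\calM_{g,n}$, by Bers's bound for hyperbolic length and Maskit's inequality \cite{Mas}. For every essential simple closed curve $\alpha$, there is a quadratic differential with a cylinder of modulus $1/\el(\alpha,X)$ whose core is homotopic to $\alpha$ \cite{Jen}.

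Let $\MF$ be the space of non-zero measured foliations on $S\setminus P$. There are curves $\alpha_1,\dots,\alpha_r$ such that $\lambda\mapsto(i(\lambda,\alpha_j))_j$ is injective on $\MF$ \cite{FLP}, and we use this map to view $\MF$ as a subset of $\RR^r$. The intersection number with any fixed curve is piecewise linear, with finitely many pieces, on the cone of weights of a train track \cite{Hat,PH}.

For each $X$, the map sending $q$ to its horizontal foliation $\lambda(q)$ is a bijection onto $\MF$ \cite{HM,Gar}. The formula $\el(\lambda(q),X)=\area(q)$ extends extremal length from simple curves to $\MF$. This function is $C^1$ in $X$ \cite{GM}, and Kerckhoff \cite{Ker} proved that
\begin{equation}\label{eq:kerckhoff}
d_\calT(X,Y)=\frac12\log\sup_{\lambda\in\MF}\frac{\el(\lambda,Y)}{\el(\lambda,X)}.
\end{equation}

\subsection*{Delaunay triangulations}

Call an isometrically immersed disk or square \emph{empty} if its interior avoids $\Sigma$. Every $q$ has a \emph{Delaunay triangulation}, meaning a triangulation by saddle connections whose triangles are inscribed in empty disks. Equivalently, the two angles opposite to any edge add up to at most $\pi$ \cite{MS,BS}.

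Let $\tau$ be a combinatorial triangulation of genus $g$ with $n$ of its vertices labelled. The set $\Delta_\tau$ consists of all choices of side vectors of a positively oriented Euclidean triangle for each face, such that paired sides agree up to sign, the above angle condition holds, and the unlabelled vertices have cone angle at least $3\pi$. It is semialgebraic, and it is non-empty for only finitely many $\tau$.

We call $q$ \emph{generic} if it has no horizontal or vertical saddle connection. Let $q_t$ be obtained from $q$ by multiplying horizontal lengths by $e^t$ and vertical ones by $e^{-t}$. For generic $q$, Gu\'eritaud \cite[Section 2]{Gue} showed that disks can be replaced by squares with horizontal and vertical sides, in a construction that recovers Agol's veering triangulations. The polygons spanned by the singularities on maximal empty squares of $q_t$ form a cellulation, whose faces we call \emph{square cells}. They are triangles except at a discrete set of times. At those times, some cells are quadrilaterals with one vertex on each side of the square, and the triangulation undergoes \emph{flips}: the diagonal from the left side to the right side is replaced by the diagonal from the top to the bottom.

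A triangle inscribed in an empty square has sides of both positive and negative slope, since otherwise its middle vertex would be interior to the square.

\section{Sparse geodesics}\label{sec:sparse}

In this section, we prove the finiteness statement on which everything else rests. By a \emph{simple geodesic} we mean a geodesic segment whose interior is embedded and avoids $\Sigma$, or a simple closed geodesic avoiding $\Sigma$. Its \emph{twist} in a cylinder is the total distance that it travels in the direction of the core while inside the cylinder, divided by the circumference.

\begin{defn}
A simple geodesic $\sigma$ is \emph{$B$-sparse} if
\begin{enumerate}[(S1)]
\item whenever $D(p,2\rho)$ is an embedded Euclidean disk disjoint from $\Sigma$, the length of $\sigma\cap D(p,\rho)$ is at most $B\rho$;
\item its twist is at most $B$ in every cylinder of modulus at least $B$.
\end{enumerate}
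\end{defn}

\subsection{Examples}

\begin{lem}\label{lem:examples}
The following are $B$-sparse for some $B=B(g,n)$:
\begin{enumerate}[(a)]
\item a shortest path between two points whose interior avoids $\Sigma$;
\item the middle closed geodesic of a cylinder of modulus at least $1/\sys(X)$;
\item a saddle connection whose interior lies in a cylinder of modulus at least $10$, with twist at most $2$;
\item for generic $q$, a side or a diagonal of a square cell, provided that this segment meets no cylinder of modulus greater than $10$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D(p,2\rho)$ be as in (S1). A \emph{strand} is a component of $\sigma\cap D(p,2\rho)$ that meets $D(p,\rho)$. For (S1) it is enough to bound the number of strands.

(a) The subpath between the first and last visits to $D(p,\rho)$ has length at most $2\rho$. A shortest path cannot cross a cylinder of modulus at least $1$ twice. It therefore meets such a cylinder in at most three arcs, each of twist at most $1/2$.

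(b) The modulus is at least some $c=c(g,n)>0$. If there is a strand, then the circumference is at least $2\rho$, so the height is at least $2c\rho$. The strands are parallel and their mutual distances are at least the height, which gives (S1). The only cylinder of modulus greater than $1/c$ that $\sigma$ can meet is its own, where its twist is $1$.

(c) The closed geodesics of the cylinder that meet $D(p,\rho)$ have total transverse measure at most $2\rho$. The segment crosses each of them once, at an angle of at least $\pi/4$, which gives (S1). It meets no other cylinder of modulus at least $1$, which gives (S2).

(d) Only (S1) needs proof. By symmetry, we may assume that $\sigma$ is at least as wide as it is tall. Shrinking the empty square, we obtain an empty square $R$ of side $\ell$ such that $\sigma$ joins its two vertical sides. Let $\iota$ be the immersion of its interior.

We claim that $\iota$ has multiplicity $O(1)$. If $N$ points have the same image, then $\iota$ has the same derivative at $N/2$ or more of them. When $N$ is large, two of these differ by a vector $v$ with $|v|<\ell/20$. By unique continuation, $\iota(z+v)=\iota(z)$ wherever both sides are defined. Hence the chords of $R$ parallel to $v$ and longer than $|v|$ map to closed geodesics of length at most $|v|$. These chords fill a strip of width at least $\ell/2$. The strip contains the midpoint of $\sigma$, since every chord through that point has length at least $\ell/2$. So $\sigma$ meets a cylinder of modulus greater than $10$, contrary to the hypothesis.

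Now pick a point of $D(p,\rho)$ on each strand. These points are at distance at least $2\rho$ from each other along $\sigma$, and $2\rho\leq\sqrt2\,\ell$ if there is a strand. The disks of radius $\rho$ around them cut out disjoint subsets of $R$, each of area at least $\pi\rho^2/8$, and $\iota$ maps these into $D(p,2\rho)$. By the claim, there are $O(1)$ strands.
\end{proof}

\subsection{Variation of the argument}

The next proof cuts the surface into disks and annuli, in the spirit of the thick-thin decomposition of \cite{Raf} and the complex cells of \cite{BN}.

\begin{prop}\label{prop:argument}
Let $f$ be a non-constant meromorphic function on $\overline X$ of degree at most $N$. Let $V\subset\CC$ be a set with $2\leq|V|\leq N$ such that $V\cup\{\infty\}$ contains $f(\Sigma)$ and the critical values of $f$. If $\sigma$ is $B$-sparse, then
\[
\sum_{v\in V}\int_\sigma|d\arg(f-v)|\leq C(g,n,N,B),
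\]
where the finitely many points of $\sigma$ above $V\cup\{\infty\}$ are omitted.
\end{prop}

\begin{proof}
In this proof, constants may also depend on $N$ and $B$. Let $\delta(z)$ be the distance from $z\in\CC$ to $V$, and write $q=h\,df^2$. The meromorphic function $h$ has degree $O(1)$ and has no zero or pole above $\CC\setminus V$, where $f$ is a covering map.

\emph{Step 1: disks.} On any sheet above $D(z,\delta(z))$, the image of a branch of $\log h$ cannot contain a large disk, for then $h$ would take some value too many times. By Bloch's theorem,
\begin{equation}\label{eq:bloch}
|d\log h|=O\bigl(|dz|/\delta(z)\bigr).
\end{equation}
So there is a constant $\kappa>0$ such that on each sheet above $D(z_0,4\kappa\delta(z_0))$, the function $\sqrt h$ differs from its value at the center by at most a tenth of that value's modulus. The flat coordinate $\int\sqrt h\,dz$ is then injective on the sheet, and the part above $D(z_0,\kappa\delta(z_0))$ lies in a flat disk to which (S1) applies. We conclude that the part of $f\circ\sigma$ in any disk $D(z_0,\kappa\delta(z_0))$ has length $O(1)$ in the metric $|dz|/\delta$. This metric dominates every $|d\arg(z-v)|$.

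\emph{Step 2: the decomposition.} Fix $v\in V$ and let $r_1<\dots<r_s$ be its distances to the other points of $V$. Put $r_0=0$ and $r_{s+1}=\infty$. Whenever $r_{i+1}>100r_i$, we have $\delta(z)\geq|z-v|/2$ on
\begin{equation}\label{eq:annulus}
\{2r_i<|z-v|<r_{i+1}/2\}.
\end{equation}
By Step 1 and the coarea formula, we can choose $r\in[4r_i,8r_i]$ and $R\in[r_{i+1}/8,r_{i+1}/4]$ such that $|f-v|$ takes the values $r$ and $R$ only $O(1)$ times along $\sigma$. Here $r=0$ or $R=\infty$ is allowed, and the count is then bounded because $\sigma$ is simple.

This gives $O(1)$ annuli $\{r<|z-v|<R\}$. Suppose that $z\notin V$ lies in none of them, and let $v$ be its nearest point in $V$. Then $\delta(z)=|z-v|$ is within a factor of $100$ of one of $r_1,\dots,r_s$. Such points are covered by $O(1)$ disks as in Step 1, so only the annuli remain.

\emph{Step 3: annuli.} A component $A$ of the preimage of one of the annuli has a coordinate $\zeta=\xi+i\eta\in\CC/2\pi i\ZZ$ in which $f-v=e^{m\zeta}$ with $1\leq m\leq N$, and $A=\{a<\xi<b\}$. Put
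\[
\eps=e^{a-\xi}+e^{\xi-b},
\]
where an infinite end contributes $0$. By Step 1, the $|d\zeta|$-length of $\sigma$ in any subannulus of $A$ of width $1$ is $O(1)$. Summing a geometric series gives
\begin{equation}\label{eq:eps}
\int_{\sigma\cap A}\eps\,|d\zeta|=O(1).
\end{equation}

By Cauchy's estimates, a holomorphic function that is $O(1)$ on the larger annulus above \eqref{eq:annulus} is equal on $A$ to its constant Laurent coefficient plus $O(\eps)$. This applies to $d\log(f-v')/d\zeta$ for every $v'\in V$, whose constant coefficient is an integer. Therefore
\[
|d\arg(f-v')|=O\bigl(|d\eta|+\eps\,|d\zeta|\bigr),
\]
and it suffices to bound $\int_{\sigma\cap A}|d\eta|$. Write $q=e^{2G}d\zeta^2$. By \eqref{eq:bloch}, the same remark applies to $G'$. So $G'=k+O(\eps)$, where $2k$ is an integer because $e^{2G}$ is single-valued.

Suppose first that $k\neq0$. By Step 2, $\sigma\cap A$ has $O(1)$ components. Parametrize one of them so that $\dot\zeta=e^{i\theta}$. Since $\sigma$ is a geodesic, $\theta+\im G$ is constant, and hence $\dot\theta=-k\sin\theta+O(\eps)$. The distance $\Theta\in[0,\pi]$ from $\theta$ to $2\pi\ZZ$ thus satisfies
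\[
\dot\Theta=-k|\sin\theta|+O(\eps)=-k|\dot\eta|+O(\eps)
\]
almost everywhere. Integrating, and using \eqref{eq:eps} and $|k|\geq1/2$, we obtain $\int|d\eta|=O(1)$.

Suppose now that $k=0$. Then $G$ is single-valued and equal to $G_0+O(\eps)$ for a constant $G_0$, and $b-a$ is finite since $q$ has finite area. We may assume that $b-a$ exceeds a large constant, for otherwise $\sigma\cap A$ has bounded $|d\zeta|$-length. Integrating over the middle circle, where $\eps$ is smallest, shows that the constant Laurent coefficient $c$ of $e^{G-G_0}$ is $1+O(\min\eps)$. The form $du=c^{-1}e^{G-G_0}d\zeta$ has period $2\pi i$, is a constant multiple of $\sqrt q$, and satisfies
\[
du=(1+O(\eps))\,d\zeta.
\]
Let $A'$ be obtained from $A$ by removing a subannulus of large bounded width at each end. The level curves of $\re u$ through points of $A'$ are closed geodesics. So $A'$ lies in a cylinder of modulus at least $(b-a-O(1))/2\pi\geq B$. By (S2) and \eqref{eq:eps},
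\[
\int_{\sigma\cap A'}|d\eta|\leq\int_{\sigma\cap A'}|\im du|+O(1)\leq2\pi B+O(1).
\]
The part of $\sigma$ in $A\setminus A'$ has bounded $|d\zeta|$-length, which finishes the proof.
\end{proof}

\subsection{Finiteness of homotopy classes}

\begin{prop}\label{prop:finite}
Fix a cell $E$ and $B\geq1$. Only finitely many homotopy classes in $S\setminus\Sigma_E$, of closed curves or of arcs between points of $\Sigma_E$, are represented for some $q\in E$ by a concatenation of at most two $B$-sparse geodesics.
\end{prop}

\begin{proof}
For $(X,q)\in E$, let $f=f_X$. Let $V$ consist of $0$, $1$, and the finite points among $f(\Sigma)$ and the critical values of $f$. For $\omega$ in the unit circle, set
\[
\Gamma(q,\omega)=f^{-1}\Bigl(\{\infty\}\cup\bigcup_{v\in V}\bigl(v+[0,\infty)\,\omega\bigr)\Bigr)\subset S.
\]
The complement of these parallel rays in $\CC$ is simply connected and contains no critical value. Hence $\Gamma(q,\omega)$ is a finite graph that contains $\Sigma_E$ and cuts $S$ into disks. These graphs form a semialgebraic family. By (D2), they fall into finitely many classes under ambient isotopies fixing $\Sigma_E$.

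The integral over $\omega$ of the number of times that a path meets the open ray from $v$ in direction $\omega$ is the total variation of $\arg(z-v)$ along the path. By Proposition~\ref{prop:argument}, a path as in the statement therefore meets some $\Gamma(q,\omega)$ a number of times bounded in terms of $g$, $n$ and $B$. Its homotopy class is determined by the sequence of sides and corners through which it enters and leaves the faces of this graph, and there are finitely many such sequences.
\end{proof}

Every pair $(X,q)$ is isomorphic to a point of one of our finitely many cells. In particular, the number of $B$-sparse saddle connections of any $q$ is bounded in terms of $g$, $n$ and $B$.

\section{The gluing maps and extremal length}\label{sec:EL}

We now combine Proposition~\ref{prop:finite} with the definability of integrals.

\subsection{The gluing maps}

Fix a cell $E$ and a topological triangulation $\tau$ of $S$ with vertex set $\Sigma_E$. After an isotopy, its edges are semialgebraic. As $E$ is contractible, we can choose a branch of $\sqrt q$ on each triangle, continuously in $q\in E$. This branch is semialgebraic, its graph being a connected component of a semialgebraic set. Let $z_\tau(q)$ be the list of its integrals along the sides of the triangles. The map $z_\tau$ is continuous on $E$, and it is definable by (D4).

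\begin{lem}\label{lem:realized}
The set $E_\tau$ of $q\in E$ for which $\tau$ is isotopic relative to $\Sigma_E$ to a triangulation by saddle connections is definable. Moreover, the Delaunay triangulations of the elements of $E$ fall into finitely many isotopy classes.
\end{lem}

\begin{proof}
Let $E^+\subseteq E$ be the definable set where $z_\tau(q)$ gives the side vectors of non-degenerate positively oriented triangles. For $q\in E^+$, gluing these triangles produces a quadratic differential $\widehat q$ marked by $(S,\Sigma_E)$, which depends continuously on $q$. We have $q\in E_\tau$ if and only if $q\in E^+$ and $\widehat q=q$ as marked differentials. So $E_\tau$ is closed in $E^+$. It is also open, because a triangulation by saddle connections persists under small deformations in a stratum. Thus $E_\tau$ is a union of connected components of $E^+$, and it is definable by (D1).

A Delaunay edge is a chord of an empty disk, so it is homotopic to the concatenation of two radii. These radii are shortest paths from the center to $\Sigma$. The second assertion follows from Lemma~\ref{lem:examples}(a) and Proposition~\ref{prop:finite}.
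\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
Fix a combinatorial type $\tau$. Choose a cell $E$, an isotopy class $\tau'$ of Delaunay triangulations over $E$, an isomorphism between $\tau$ and $\tau'$ respecting labels and orientation, and branches of $\sqrt q$ on the triangles. By Lemma~\ref{lem:realized}, there are finitely many such choices, and each gives a definable subset
\[
\{(z_{\tau'}(q),[q]):q\in E_{\tau'},\ z_{\tau'}(q)\in\Delta_\tau\}
\]
of $\Delta_\tau\times\calQ_{g,n}$. Their union is the graph of the gluing map.

The images of the finitely many gluing maps cover $\calQ_{g,n}$. Hence a subset of $\calQ_{g,n}$ is definable if and only if all of its preimages are. Since strata are quasi-projective, the last assertion follows from (D5).
\end{proof}

\subsection{Extremal length}

\begin{thm}\label{thm:EL}
Let $U$ be a chart. The map $q\mapsto\lambda(q)$ on the quadratic differentials over $U$ is definable, and so is $\el:\MF\times U\to\RR$. If $U'$ is also a chart and $\phi\in\Mod$, then $(X,Y)\mapsto d_\calT(X,\phi Y)$ is definable on $U\times U'$.
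\end{thm}

\begin{proof}
By Lemma~\ref{lem:realized}, finitely many definable sets $E_\tau$ cover the differentials over $U$. For $q\in E_\tau$, each triangle has a unique side whose vector $z$ maximizes $|\im(e^{i\theta}z)|$ for all small $\theta>0$. Partition $E_\tau$ into finitely many definable pieces according to these sides.

On one piece, smooth the dual graph of $\tau$ so that the large half-branch at each switch crosses the chosen side. A cusp of the resulting track points to a corner of a triangle exactly when that corner contains the direction $\pm e^{-i\theta}$. So the complementary region around a vertex of angle $k\pi$ has $k$ cusps. Since $k\geq3$ away from $P$ and $k\geq1$ on $P$, we obtain a train track on $S\setminus P$. It carries $\lambda(q)$, with weight $|\im z|$ on the branch dual to an edge with vector $z$.

It follows that $q\mapsto i(\lambda(q),\alpha)$ is definable for every curve $\alpha$. In particular, $q\mapsto\lambda(q)$ is definable. The area of $q$ is a quadratic form in the side vectors. The graph of $\el$ is the image of $(X,q)\mapsto(\lambda(q),X,\area(q))$, and is therefore definable.

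The map $\lambda\mapsto\phi^{-1}\lambda$ is definable because $i(\phi^{-1}\lambda,\alpha_j)=i(\lambda,\phi\alpha_j)$. Since $\el(\lambda,\phi Y)=\el(\phi^{-1}\lambda,Y)$, the last assertion follows from \eqref{eq:kerckhoff}.
\end{proof}

\begin{prop}\label{prop:systoles}
For each chart $U$, there is a finite set $\calS_U$ of essential simple closed curves that contains every curve realizing $\sys(X)$ for some $X\in U$.
\end{prop}

\begin{proof}
By Jenkins's theorem, such a curve is the middle geodesic of a cylinder of modulus $1/\sys(X)$ for some quadratic differential on $X$. Apply Lemma~\ref{lem:examples}(b) and Proposition~\ref{prop:finite}.
\end{proof}

\section{Minimizing geodesics in moduli space}\label{sec:minimizing}

To pass from $d_\calT$ to $d$, we need the following reduction, which we prove in this section.

\begin{prop}\label{prop:reduction}
For any charts $U$ and $U'$, there is a finite set $\Phi\subset\Mod$ such that $d(X,Y)=\min_{\phi\in\Phi}d_\calT(X,\phi Y)$ for all $(X,Y)\in U\times U'$.
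\end{prop}

Until the end of the section, $q$ is generic and $X_t$ is the Riemann surface underlying $q_t$. We assume that the segment $(X_t)_{0\leq t\leq T}$ is \emph{minimizing}, meaning that $d(X_0,X_T)=T>0$. The surfaces $q_t$ share their saddle connections and cylinders. For $s<t$, the identity map $X_s\to X_t$ is affine with dilatation $e^{2(t-s)}$.

\begin{lem}\label{lem:improve}
For $0\leq s<t\leq T$, no quasiconformal homeomorphism $X_s\to X_t$ fixing the punctures has dilatation at most $e^{2(t-s)}$ almost everywhere and smaller than this on a non-empty open set.
\end{lem}

\begin{proof}
Since $d(X_s,X_t)=t-s$, such a map would be extremal in its homotopy class, with maximal dilatation $e^{2(t-s)}$. By Teichm\"uller's uniqueness theorem, its dilatation would be constant.
\end{proof}

\subsection{Long cylinders}

\begin{lem}\label{lem:intervals}
The interval $[0,T]$ can be cut into $O(1)$ closed intervals $I$ with the following property. There is a family $\calC$ of disjoint cylinders whose moduli are at least $10$ throughout $I$, while all other cylinders have modulus at most $10$ throughout $I$. Each $C\in\calC$ contains the interior of a saddle connection $\sigma_C$ whose twist is at most $2$ throughout $I$.
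\end{lem}

\begin{proof}
Let $\sigma$ be a saddle connection running across a cylinder $C$. Let $z(t)$ be the ratio of the vectors of $\sigma$ and of the core of $C$ in $q_t$, with orientations such that $\im z(t)>0$. Then $\im z(t)$ is the modulus of $C$ and $|\re z(t)|$ is the twist of $\sigma$. The dilatation of the real linear map taking $(1,z)$ to $(1,z')$ is the exponential of the hyperbolic distance between $z$ and $z'$. In particular, $z(t)$ moves along a hyperbolic geodesic.

We claim that $|\re z(t)-\re z(s)|\leq1/2$ on $[0,T]$. Otherwise, one of $z(t)\pm1$ is closer to $z(s)$ than $z(t)$ is. The corresponding affine Dehn twist of $C$, extended by the identity, is a map $X_s\to X_t$ that contradicts Lemma~\ref{lem:improve}.

The times at which $C$ has modulus greater than $10$ form an interval. Suppose that it is non-empty. Then either the modulus is largest at $0$ or $T$, or $z(t)$ passes the top of a semicircle of radius greater than $10$ and stays above height $9$ by the claim. In both cases, $C$ has modulus greater than $9$ at time $0$ or $T$. Cylinders of modulus greater than $1$ at a given time are disjoint, so there are $O(1)$ such $C$. We cut $[0,T]$ at the endpoints of their intervals. Finally, we choose $\sigma_C$ with twist at most $1$ at some time in $I$ and apply the claim again.
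\end{proof}

Fix one of these intervals $I$. Performing the flips one at a time, we obtain a sequence of triangulations, each refining the square cells at some time in $I$. The first and last of them correspond to the endpoints of $I$. We call an edge, or a flip, \emph{outer} if the edge, or the quadrilateral of the flip, is disjoint from the cylinders of $\calC$.

\begin{lem}\label{lem:cellulation}
For each triangulation in the sequence, the outer edges and the arcs $\sigma_C$ form a cellulation of the surface by disks, with vertex set $\Sigma$ and with $O(1)$-sparse edges. This cellulation changes only at outer flips.
\end{lem}

\begin{proof}
Suppose that a polygon with singular vertices, inscribed in an empty square $R$, meets a cylinder $C\in\calC$ of circumference $w$ and height $H\geq10w$. Develop $C$ as a strip across $R$. No vertex of the polygon lies in the open strip, so there are vertices on both sides of it, and the side of $R$ is at least $H/\sqrt2>7w$. The boundary lines of the strip are neither horizontal nor vertical, and they carry singularities with gaps of at most $w$. Each of them thus meets $R$ in a segment of length at most $w$. Hence the part of $R$ outside the strip consists of two corner triangles, possibly reduced to points, of diameter at most $w$.

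A segment between vertices in the same corner is too short to cross $C$, so it misses $C$. A segment between vertices in different corners crosses $C$ once, and its two remaining pieces have length at most $w$. It cannot also cross another $C'\in\calC$, since this would give $H'\leq w\leq H/10$ and, by symmetry, $H\leq H'/10$.

Therefore a triangle that meets $C$ has two sides crossing $C$ once, and it meets no other member of $\calC$. Its third side is outer. These triangles form a cyclic chain along the core of $C$. Together with the crossing edges, their interiors make up an open annulus, which $\sigma_C$ cuts into a disk. This gives the cellulation, whose edges are sparse by Lemma~\ref{lem:examples}(c) and (d).

If the quadrilateral of a flip meets $C$, then both diagonals are longer than $w$ and so cross $C$. Such a flip does not affect the outer edges.
\end{proof}

\subsection{Counting flips}

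\begin{lem}\label{lem:flips}
There are $O(1)$ outer flips during $I$.
\end{lem}

\begin{proof}
Let $x(e)$ and $y(e)$ be the width and height of an edge $e$, measured in $q_0$. The height of a triangle is the largest height of a side, which is the sum of the other two, and likewise for widths. In a flip, the new edge is taller than the other five edges involved, and the old edge is wider than the other five.

Label the outer edges by elements of a fixed finite set, letting each new edge inherit the label of the edge it replaces. The height attached to a label increases at each of its flips, so a given saddle connection is created $O(1)$ times. Condition (S1) is preserved, up to a constant, by flowing for time at most $1$. Condition (S2) holds for outer edges throughout $I$. So the outer edges created during a time interval of length $1$ are all $O(1)$-sparse on a single surface. By Proposition~\ref{prop:finite},
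\begin{equation}\label{eq:rate}
\text{there are $O(1)$ outer flips per unit of time.}
\end{equation}

\emph{Step 1: a recurrent region.} Suppose that the lemma fails. Then the labels of successive outer flips spell arbitrarily long words, as the minimizing segment and $I$ vary. Choose a set $J$ of labels, minimal for inclusion, such that these words contain arbitrarily long blocks of consecutive letters from $J$. By minimality, there is a number $b$ such that every block of $b$ letters from $J$ uses all of $J$. From now on, constants may depend on $b$.

Take a very long block. Call an outer edge \emph{active} if its label is in $J$, and \emph{frozen} otherwise. Let $\Omega$ be a component of the complement of $\Sigma$ and the frozen edges that contains an active edge. The sides of the annuli in Lemma~\ref{lem:cellulation} are never flipped, so $\Omega$ is disjoint from these annuli. Let $\tau_0,\dots,\tau_N$ be the successive triangulations of $\Omega$ during the block, where $\tau_j$ is created at time $t_j$. We can take $N$ as large as we like. Every triangle of $\tau_j$ has an active side, and every active edge is flipped within $b$ steps, both forward and backward.

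Let $x_j$ and $y_j$ be the largest width and height of a triangle of $\tau_j$. Then
\[
y_j\leq y_{j+1}\leq2y_j\qquad\text{and}\qquad x_{j+1}\leq x_j\leq2x_{j+1}.
\]

\emph{Step 2: active edges have comparable sizes.} Let $L=b(m+1)$, where $m=O(1)$ is the number of triangles. We claim that every active edge $e$ of $\tau_j$ satisfies
\begin{equation}\label{eq:spread}
y(e)\geq y_{j-L}\qquad\text{and}\qquad x(e)\geq x_{j+L}.
\end{equation}
Here and below, we only use indices with $L<j<N-L$.

Start at step $j-L$, and call a triangle \emph{tall} if its height is at least $y_{j-L}$. A flip involving a tall triangle produces two tall triangles. If some triangle is not tall, then some active edge separates a tall triangle from one that is not. This remains so until the number of tall triangles increases, which happens at the latest when that edge is flipped. After $bm$ steps, all triangles are tall. After $b$ more steps, every active edge has been replaced by one of height at least $y_{j-L}$. The inequality for widths follows by reversing time.

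Thus $x(e)\asymp x_j$ and $y(e)\asymp y_j$ for the active edges of $\tau_j$. Since the $j$-th flip takes place in a square of $q_{t_j}$, we also have
\begin{equation}\label{eq:time}
e^{2t_j}\asymp y_j/x_j.
\end{equation}

\emph{Step 3: heights grow and widths shrink.} Suppose that every triangle of $\tau_i,\dots,\tau_j$ has a frozen side. Frozen sides have height at most $y_i$ and width at most $x_j$. So each flip in this range increases the largest height by at most $y_i$ and decreases the largest width by at most $x_j$. This gives
\[
y_j\leq(j-i+1)\,y_i\qquad\text{and}\qquad x_i\leq(j-i+1)\,x_j.
\]
By \eqref{eq:time}, $t_j-t_i\leq\log(j-i+1)+O(1)$. Together with \eqref{eq:rate}, this forces $j-i=O(1)$.

Hence the indices $k$ for which $\tau_k$ has a triangle with three active sides occur with bounded gaps. For such $k$, \eqref{eq:spread} gives $y_k\geq2y_{k-L}$ and $x_k\geq2x_{k+L}$. It follows that both
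\[
\alpha=x_i/x_j\qquad\text{and}\qquad\beta=y_j/y_i
\]
tend to infinity uniformly as $j-i\to\infty$.

\emph{Step 4: a better map.} Orient the edges of each $\tau_j$, keeping the orientations of the frozen edges fixed. For each triangle, record in counterclockwise order its vertices and the labels, orientations and signs of slope of its sides. There are $O(1)$ possible records. If $N$ is large, we can find $i<j$ with the same record and with $j-i$ as large as we like.

Define $F:X_{t_i}\to X_{t_j}$ to be the identity outside $\Omega$, and to map each triangle of $\tau_i$ affinely onto the corresponding triangle of $\tau_j$. These maps agree along the edges, so $F$ is an orientation-preserving piecewise affine homeomorphism that fixes $\Sigma$.

To estimate its dilatation on $\Omega$, use the coordinates $(x/x_i,y/y_i)$ on the source and $(x/x_j,y/y_j)$ on the target. By \eqref{eq:time}, this changes the dilatation by a bounded factor. In a given triangle, choose an active side $e$ and a side $e'$ whose slope has the opposite sign. In both source and target, the two coordinates of $e$ have absolute value $\asymp1$, so the angle between the lines of $e$ and $e'$ is bounded below. The dilatation is therefore $O(\max(\rho,1/\rho))$, where $\rho$ is the factor by which the length of $e'$ changes. If $e'$ is active, then $\rho\asymp1$. If $e'$ is frozen, then its two coordinates are multiplied by $\alpha$ and $1/\beta$, so $1/\beta\leq\rho\leq\alpha$.

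The dilatation of $F$ on $\Omega$ is thus $O(\max(\alpha,\beta))$, whereas $e^{2(t_j-t_i)}\asymp\alpha\beta$ by \eqref{eq:time}. When $j-i$ is large, this contradicts Lemma~\ref{lem:improve}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Let $\Phi$ be the set of $\phi\in\Mod$ for which some generic minimizing segment joins a point $X\in U$ to a point $\phi Y$ with $Y\in U'$. We first show that $\Phi$ is finite. We use that a homeomorphism between two cellulations is determined up to isotopy by its action on oriented edges.

Lemmas~\ref{lem:intervals}, \ref{lem:cellulation} and \ref{lem:flips} attach to the segment a sequence of $O(1)$ cellulations. The first one is sparse on $X\in U$. By Proposition~\ref{prop:finite}, it belongs to a finite list after an isotopy fixing $P$. Two consecutive cellulations either differ by a flip or are both sparse for the same $q_t$. In the second case, Proposition~\ref{prop:finite} shows that the pair is one of finitely many up to homeomorphism. In both cases, a cellulation has finitely many possible successors up to isotopy. So the last cellulation belongs to a finite list. Its image under $\phi^{-1}$ is sparse on $Y\in U'$, and also belongs to a finite list up to isotopy fixing $P$. This leaves finitely many possibilities for $\phi$.

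Now fix $X\in U$. Within a stratum, having a horizontal or vertical saddle connection in a given homotopy class is a locally closed condition. The non-generic differentials on $X$ thus form an $F_\sigma$ set. It has empty interior, since all but countably many rotations of any differential are generic. By Teichm\"uller's homeomorphism and the Baire category theorem, there is a dense set of $Y\in U'$ for which all the segments from $X$ to the orbit of $Y$ are generic. The formula in the proposition holds for these $Y$, and it extends to all of $U'$ because both sides are continuous.
\end{proof}

\section{Finishing the proof}\label{sec:last}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On a chart $U$, Proposition~\ref{prop:systoles} expresses $\sys$ as the minimum of the functions $\el(\alpha,\cdot)$ for $\alpha$ in the finite set $\calS_U$. On a product of charts, Proposition~\ref{prop:reduction} expresses $d$ as the minimum of finitely many functions $d_\calT(X,\phi Y)$. All of these functions are definable by Theorem~\ref{thm:EL}. The finitely many charts map semialgebraically to $\calM_{g,n}$ and their images cover it, so the graphs of $\sys$ and $d$ are definable.
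\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:systole}]
The function $\sys$ is continuous, being locally a finite minimum of continuous functions. Statements (1), (2) and (4) are then (D1), (D3) and (D2) applied to it.

The strict local maxima of a function on $\calM_{g,n}$ form a countable set. Here that set is definable, so it is finite by (D1).

Fix a chart $U$ and a subset $\calS\subseteq\calS_U$. Let $Z$ be the definable set of points of $U$ where the systole is realized exactly by $\calS$. At a perfect point of $Z$, the differentials of the differences $\el(\alpha,\cdot)-\el(\beta,\cdot)$ for $\alpha,\beta\in\calS$ span the cotangent space. These differences vanish on $Z$, so the point is isolated in $Z$ by the inverse function theorem. A definable set has finitely many isolated points.

The critical points in $Z$ also form a definable set, which we partition into finitely many cells. Along one cell, the functions $\el(\alpha,\cdot)$ for $\alpha\in\calS$ all agree with $\sys$, and at each point some convex combination of their differentials vanishes. Hence $\sys$ has zero derivative along the cell and is constant on it. There are finitely many pairs $(U,\calS)$, which proves (3).
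\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:metric}]
Balls, spheres and cut loci are described by first-order formulas in $d$, with the center and radius as parameters. They form definable families by Theorem~\ref{thm:main}, so they have finitely many homeomorphism types by (D2). Closed balls and spheres are compact, hence homeomorphic to finite simplicial complexes by (D1).
\end{proof}

\end{document}
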